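\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newenvironment{pf}{\par\noindent{\bf Proof: }}{\hfill$\Box$\par\medskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\lrar}{\longrightarrow}
\newcommand{\Al}{A_{\rm lin}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\title{Birationality of base point free line bundles on Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

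\begin{document}
\maketitle

\begin{abstract}
Let $L$ be an ample base point free line bundle, of any type, on any complex
abelian variety. We show that the morphism $\phi_L$ fails to be birational
onto its image exactly when there is an abelian subvariety of one of two
explicit kinds, and we describe the degree of $\phi_L$ and the normalization
of its image. This replaces the genericity assumption in Iyer's birationality
theorem for the types $(1,...,1,2,...,2,4,...,4)$ by explicit conditions. We
also show that the criterion is false when $L$ has base points.
\end{abstract}

Mathematics Subject Classification: 14C20, 14F17, 14K05, 14K25.

\section{Introduction}
Let $A$ be a complex abelian variety of dimension $g$. An ample line bundle
$L$ of type $\delta=(\delta_1,...,\delta_g)$ on $A$ gives a rational map
$\phi_L$ to a projective space of dimension $\delta_1\cdots\delta_g-1$. We ask
when $\phi_L$ is birational, by which we always mean birational onto its image.

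For $\delta_1\geq 2$ the answer is classical (see [2], Chapter 4, and [12]).
For surfaces of type $(1,4)$, Birkenhake, Lange and van Straten [3] determined
the exceptional pairs $(A,L)$: a morphism $\phi_L$ which is not birational is
a double cover of a surface birational to an elliptic scroll. For primitive
line bundles in arbitrary dimension, the known results mainly concern generic
pairs. Debarre, Hulek and Spandaw proved that $\phi_L$ is birational for a
generic pair of type $(1,...,1,d)$ with $d\geq g+2$ ([6], Proposition 6).
Nagaraj and Ramanan [11] studied the type $(1,2,...,2)$. Iyer obtained the
following extension of the birational case of [3].

\begin{thm}\label{iyer}
{\rm (See [9], Theorem 1.2 a).)} Let $g\geq 3$ and
$\delta=(1,...,1,2,...,2,4,...,4)$, where $1$ and $4$ each occur $s\geq 1$
times. Then $\phi_L$ is a birational morphism for a generic pair $(A,L)$ of
type $\delta$.
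\end{thm}

Unlike the theorem of [3], this does not say which pairs are exceptional. We
determine them, for every type and in every dimension, whenever $\phi_L$ is a
morphism.

Write $L_B$ for the restriction of $L$ to a non-zero abelian subvariety
$B\subset A$; the case $B=A$ is allowed. We call $B$
\begin{itemize}
\item \emph{linear}, if $h^0(L_B)=\dim B+1$;
\item \emph{of Kummer type}, if $K(L_B)=\ker(1-u)$ for an automorphism $u$ of
prime order of the polarized abelian variety $(B,c_1(L_B))$.
\end{itemize}
For instance, $B$ is of Kummer type with $u=-1$ precisely when $L_B$ has type
$(2,...,2)$. Our main result is

\begin{thm}\label{main}
Let $L$ be an ample base point free line bundle on an abelian variety $A$.

a) The morphism $\phi_L$ is birational if and only if $A$ has no abelian
subvariety which is linear or of Kummer type.

b) The maximal linear subvarieties $B_1,...,B_k$, $k\geq 0$, are pairwise
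orthogonal for $L$, and their sum $\Al$ is isomorphic to
$B_1\times...\times B_k$. Put $b_i=\dim B_i$. There is a commutative diagram
\[
\begin{array}{ccc}
A & \stackrel{\phi_L}{\lrar} & \phi_L(A)\\
\downarrow{\!\pi} & & \uparrow{\!\nu}\\
P & \lrar & P/G
\end{array}
\]
where $P$ is a bundle over $A/\Al$ with fibre
$\PP^{b_1}\times...\times\PP^{b_k}$, $G$ is a finite group of automorphisms of
$P$, and $\nu$ is the normalization map. The group $G$ acts on $A/\Al$, and
only its identity element acts there by a translation. Moreover
\[
\deg\phi_L=|G|\cdot(b_1+1)!\cdots(b_k+1)!.
\]

c) If $k=0$, then $P=A$ and $G$ is isomorphic to the group of automorphisms
of $(A,c_1(L))$ which fix $K(L)$ pointwise.
\end{thm}

For a surface of type $(1,4)$, the only possible obstruction in a) is an
elliptic curve of degree $2$. In general, a) gives the following numerical
criteria.

\begin{cor}\label{num}
Let $L$ be ample and base point free.

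a) Suppose $h^0(L_B)\geq 2^{\dim B}$ for all non-zero abelian subvarieties
$B$. Then $\phi_L$ is birational if and only if no $L_B$ has type $(2,...,2)$.

b) Suppose $A$ is simple and $h^0(L)\geq g+2$. Then $\phi_L$ is birational,
except possibly when $\delta=(1,...,1,\ell,...,\ell)$, with a prime $\ell$
occurring exactly $g/(\ell-1)$ times.
\end{cor}

For the types of \ref{iyer} we obtain

\begin{thm}\label{types}
Let $L$ be an ample line bundle of type $(1,...,1,2,...,2,4,...,4)$ on $A$,
where $1$ and $4$ each occur $s\geq 1$ times.

a) If $A$ is simple and $L$ is base point free, then $\phi_L$ is birational.

b) If $A$ is simple and $s\leq 2$ (which always holds for $g\leq 5$), then $L$
is base point free. Hence $\phi_L$ is a birational morphism.

c) Let $(A,L)$ be any polarized threefold of type $(1,2,4)$. Then $\phi_L$ is
birational if and only if there is no abelian subvariety $B$ with $L_B$ of
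type $(1)$, $(2)$, $(1,2)$, $(1,3)$ or $(2,2)$. In this case $\phi_L$ is a
morphism.
\end{thm}

One would like to drop base point freeness from \ref{main}, at least when $A$
is simple and $h^0(L)\geq g+2$. This is impossible: in \ref{example} we give
counterexamples in every dimension $g\geq 5$, with
$h^0(L)=2^{\lceil g/2\rceil}$. We do not know whether \ref{types} b) holds for
$s\geq 3$.

The shape of \ref{main} b) recalls the results of Debarre [5], Hwang and Mok
[8], and Demailly, Hwang and Peternell [7], by which a \emph{smooth} image of
an abelian variety has a finite \'etale cover which is a product of projective
spaces and an abelian variety. Here nothing is assumed about the singularities
of the image. We use instead that the linear system is complete.

As in [6], we study a component of the set of pairs $(x,x')$ with
$\phi_L(x)=\phi_L(x')$. A constant vector field at $x'$ can be read as a
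multivalued vector field at $x$. We show that if it is branched, then the
tangent space to the image at $\phi_L(x)$ contains $\phi_L(x+a)$, for all $a$
in a translate of a non-zero abelian subvariety. When $A$ is simple, this
forces the image to be the whole projective space. The proof combines the
action of the theta group with the following two results.

\begin{thm}\label{CJ}
{\rm (Chen and Jiang, see [4], Theorem 1.1.)} Let $p:Y\lrar A$ be a
generically finite morphism from a smooth projective variety. Then
$p_*\omega_Y$ is a finite direct sum $\bigoplus_i\pi_i^*\cF_i\otimes\alpha_i$,
where $\pi_i:A\lrar A/Z_i$ is the quotient by an abelian subvariety $Z_i$,
$\cF_i$ is an M-regular coherent sheaf on $A/Z_i$, and $\alpha_i\in\Pic^0(A)$
has finite order.
\end{thm}

\begin{thm}\label{PaPo}
{\rm (Pareschi and Popa, see [13], Section 2.)} Let $\cF$ be an M-regular
sheaf on an abelian variety. Then the evaluation map
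$\bigoplus_{\beta\in U}H^0(\cF\otimes\beta)\otimes\beta^{-1}\lrar\cF$ is
surjective, for every non-empty open subset $U$ of $\Pic^0$.
\end{thm}

\noindent{\bf Notation:}
We put $V=H^0(L)$ and $\phi=\phi_L$, and $\PP$ is the space of lines in $V^*$.
For a linear subspace $Z\subset\PP$, $\hat Z\subset V^*$ is the cone over $Z$.

$\psi_L:A\lrar\Pic^0(A)$ is the isogeny $a\mapsto t_a^*L\otimes L^{-1}$, and
$K(L)$ is its kernel.

For $\epsilon\in K(L)$, the theta group gives an operator $\rho_\epsilon$ on
$V^*$, defined up to a scalar, with
$\phi\circ t_\epsilon=\rho_\epsilon\circ\phi$. The $\rho_\epsilon$ form a
basis of $\End(V^*)$. They are eigenvectors for the conjugation action of
$K(L)$, with pairwise distinct characters (see [2], Chapter 6). So a subspace
of $\End(V^*)$ which is stable under this action is spanned by some of the
$\rho_\epsilon$.

For an abelian subvariety $B$, $T_B$ is its tangent space at $0$, and
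$B^\perp$ is the complementary abelian subvariety for $L$. We have
$\psi_L(B)=\Pic^0(A/B^\perp)$, and the pullback of $L$ to $B\times B^\perp$ is
$L_B\boxtimes L_{B^\perp}$ (see [2], 5.3). We regard $V$ as a subspace of
$H^0(L_B)\otimes H^0(L_{B^\perp})$.

$\lambda$ is the invariant K\"ahler form in $c_1(L)$. We write
$\lambda=\lambda_B+\lambda_{B^\perp}$, where $\lambda_B$ is semipositive with
kernel $T_{B^\perp}$, and $\lambda_{B^\perp}$ is semipositive with kernel
$T_B$.

For a prime divisor $D\subset A$, $\St(D)$ is the identity component of the
group of translations preserving $D$.

Except in \ref{restr}, $L$ is assumed base point free in Sections 2--5. Then
$\phi$ is finite, and every $L_B$ is base point free.

\section{Restriction to abelian subvarieties}

\begin{lemma}\label{restr}
Let $L$ be any ample line bundle and $B\neq 0$ an abelian subvariety.

a) If $\phi_{L_B}$ is not birational, then neither is $\phi_L$.

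b) If $W\subset H^0(L_B)$ is a subspace with
$V\subset W\otimes H^0(L_{B^\perp})$, then $W=H^0(L_B)$.
\end{lemma}
\begin{pf}
a) The restriction of $\phi_L$ to $x+B$, for a general $x\in B^\perp$, is
$\phi_{L_B}$ followed by a linear projection. A birational map would be
birational on a general coset.

b) The kernel of $B\times B^\perp\lrar A$ consists of the pairs $(n,-n)$ with
$n\in B\cap B^\perp$, and $V$ is its space of invariants. The pair $(n,-n)$
acts as $R_n\otimes R'_n$, where $R_n$ and $R'_n$ are operators of the two
theta groups, lying over $n$ and $-n$. So $V$ is the image of
$\sum_nR_n\otimes R'_n$. If a linear form $\xi$ vanishes on $W$, then
$\sum_n(\xi\circ R_n)\otimes R'_n=0$. The $R'_n$ are linearly independent,
hence $\xi=0$.
\end{pf}

\begin{lemma}\label{linear}
A non-zero abelian subvariety $B$ is linear if and only if $\phi(x+B)$ is a
linear subspace of $\PP$ for general $x\in A$.
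\end{lemma}
\begin{pf}
Let $b=\dim B$. For $x\in B^\perp$, let $W_x\subset H^0(L_B)$ be the image of
$V$ under restriction to $B\times\{x\}$. It is base point free, so
$\dim W_x\geq b+1$, and equality means that $\phi(x+B)$ is a linear space. If
$B$ is linear, equality holds for all $x$.

Conversely, suppose equality holds for general $x$. By semicontinuity it holds
for all $x$. So $x\mapsto W_x$ is a morphism from $B^\perp$ to the
Grassmannian of $(b+1)$-dimensional subspaces of $H^0(L_B)$. Suppose this
Grassmannian is not a point. The subspaces with a base point on $B$ form a
hypersurface in it, namely the Chow hypersurface of $\phi_{L_B}(B)$. Its
complement is affine and contains all the $W_x$. Hence $W_x$ does not depend
on $x$, which contradicts \ref{restr} b).
\end{pf}

\begin{pro}\label{orth}
If two linear subvarieties $B_1$ and $B_2$ are not orthogonal, then $B_1+B_2$
is linear. In particular, the maximal linear subvarieties are pairwise
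orthogonal and finite in number.
\end{pro}
\begin{pf}
We may assume $A=B_1+B_2$. Let $x\in A$ be general and let $m$ be a general
line in $\phi(x+B_1)$. By Bertini's theorem, its inverse image $C$ in $x+B_1$
is an irreducible curve, of class $\lambda^{\dim B_1-1}\cdot[B_1]$. As $B_1$
is not contained in $B_i^\perp$, we have $\int_C\lambda_{B_i}>0$ for $i=1,2$.

The cones over the embedded tangent spaces of $\phi(A)$ at the general points
of $m$ extend to a subbundle $\cS\subset V^*\otimes\cO_m$ of rank $g+1$. Write
$\cS=\cS_0\oplus\cS_1$, where $\cS_0$ is trivial and $\cS_1$ is a sum of line
bundles of degree $\leq -1$.

Fix $i$ and a point $b\in B_i$. Choose a smooth irreducible finite cover $C'$
of $C$ on which the map to $A$ lifts to a map
$z\mapsto(z_1,z_2)\in B_i\times B_i^\perp$. The point $\phi(b+z_2)$ lies in
the linear space $\phi(z+B_i)$, hence in the tangent space at $\phi(z)$. It
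therefore defines a line subbundle of $\cS_{C'}$, of degree
\[
-\int_{C'}\lambda_{B_i^\perp}>-\int_{C'}\lambda .
\]
The summands of $(\cS_1)_{C'}$ have degree at most $-\int_{C'}\lambda$. So
this line subbundle lies in $(\cS_0)_{C'}$. As $i$ and $b$ vary, these
subbundles span the general fibre of $\cS$, because $T_{B_1}+T_{B_2}=T_A$.
Thus $\cS$ is trivial, and the tangent space is constant along $m$.

It follows that the tangent space is constant along $\phi(x+B_1)$ and, by
symmetry, along $\phi(x+B_2)$. Hence it is constant, and $\phi(A)=\PP$.
\end{pf}

\section{Vector fields along the image}

Let $A^o\subset A$ be the open set where $d\phi$ is injective, and let $B$ be
an abelian subvariety. For $x\in A^o$, let $\TT_{B,x}\subset\PP$ be the linear
subspace through $\phi(x)$ with tangent space $d\phi_x(T_B)$. Consider the
closed subset
\[
\Sigma_B=\{a\in A:\ \phi(x+a)\in\TT_{B,x}\mbox{ for all }x\in A^o\}.
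\]
Let $\cT_B$ be the saturation of $d\phi(T_B\otimes\cO_A)$ in $\phi^*T_\PP$.

\begin{lemma}\label{twist}
If $\alpha\in\Pic^0(A)$ and $H^0(\cT_B\otimes\alpha)\neq 0$, then
$\alpha\in\psi_L(\Sigma_B)$.
\end{lemma}
\begin{pf}
As $0\in\Sigma_B$, we may assume that $\alpha$ is non-trivial. Then all its
cohomology vanishes. Write $L\otimes\alpha\simeq t_a^*L$. The Euler sequence
\[
0\lrar\cO_A\lrar V^*\otimes L\lrar\phi^*T_\PP\lrar 0
\]
gives
\[
H^0(\phi^*T_\PP\otimes\alpha)=V^*\otimes H^0(t_a^*L)=\End(V^*).
\]
The section given by $R\in\End(V^*)$ lies in $\cT_B\otimes\alpha$ if and only
if $R$ maps the line $\widehat{\phi(x+a)}$ into $\hat\TT_{B,x}$, for all
$x\in A^o$.

For $\epsilon\in K(L)$ we have $\TT_{B,x+\epsilon}=\rho_\epsilon\TT_{B,x}$.
So $\rho_\epsilon^{-1}R\rho_\epsilon$ satisfies this condition whenever $R$
does. The non-zero space of such $R$ therefore contains some $\rho_\epsilon$.
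This means that $a+\epsilon\in\Sigma_B$, and $\psi_L(a+\epsilon)=\alpha$.
\end{pf}

Let $p:Y\lrar A$ be a generically finite surjective morphism, with $Y$ smooth,
irreducible and projective. A \emph{$B$-field} on $Y$ is a global section
$\zeta$ of $p^*\phi^*T_\PP$ such that $\zeta(y)\in d\phi_{p(y)}(T_B)$ for
general $y$. Over the open set where $p$ is finite and \'etale, we may view
$\zeta$ as a multivalued section of $\phi^*T_\PP$. We say that $\zeta$ is
\emph{branched} along a prime divisor $D\subset A$ if one of its
determinations changes when it is continued along a small loop around a
general point of $D$.

\begin{pro}\label{key}
If a $B$-field is branched along $D$, then $\Sigma_B$ contains a translate of
$\St(D)^\perp$ by a torsion point.
\end{pro}
\begin{pf}
Let $\zeta$ be the $B$-field. Identify $\omega_A$ with $\cO_A$, and let
$\Tr:p_*\omega_Y\lrar\cO_A$ be the trace. Consider the homomorphism
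\[
\tau:p_*\omega_Y\lrar\phi^*T_\PP,\qquad \eta\mapsto\Tr(\eta\zeta).
\]
Its image lies generically in $\cT_B$. Hence it lies in $\cT_B$, which is
saturated. Using \ref{CJ}, write $\tau=\sum_i\tau_i$, where $\tau_i$ factors
through the projection onto $\pi_i^*\cF_i\otimes\alpha_i$.

Case 1: There is an $i$ with $\tau_i\neq 0$ and $Z_i\subset\St(D)$. By
\ref{PaPo}, the set of $\beta\in\Pic^0(A/Z_i)$ with
$H^0(\cT_B\otimes\alpha_i^{-1}\otimes\pi_i^*\beta)\neq 0$ meets every
non-empty open set. It is closed, so it is all of $\Pic^0(A/Z_i)$. By
\ref{twist}, $\psi_L(\Sigma_B)$ contains
$\alpha_i^{-1}\otimes\psi_L(Z_i^\perp)$. The inverse image of this coset in
$A$ is a finite union of torsion translates of $Z_i^\perp$. For dimension
reasons, one of them lies in $\Sigma_B$. As $\St(D)^\perp\subset Z_i^\perp$,
the assertion follows.

Case 2: There is no such $i$. Then $\pi_i(D)=A/Z_i$ whenever $\tau_i\neq 0$.
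Fix such an $i$, and a non-empty affine open set $W\subset A/Z_i$ on which
$\cF_i$ is free. Over $U=\pi_i^{-1}(W)$ we can write
\[
\tau_i=\sum_je_{ij}\circ\xi_{ij},\qquad
\xi_{ij}:p_*\omega_Y\lrar\alpha_i,\quad e_{ij}:\alpha_i\lrar\cT_B .
\]
The trace identifies $p_*\cO_Y$ with the dual of $p_*\omega_Y$. Indeed, both
sheaves are reflexive, and outside a set of codimension $2$ this is duality
for a finite morphism. So $\xi_{ij}(\eta)=\Tr(f_{ij}\eta)$ for some
$f_{ij}\in H^0(p^{-1}U,p^*\alpha_i)$. As the trace form is non-degenerate,
\[
\zeta=\sum_{i,j}(p^*e_{ij})(f_{ij})
\]
on a dense open subset of $Y$.

Let $n$ be the order of $\alpha_i$. Then $f_{ij}^n$ is a regular function on
$p^{-1}U$, which is proper over $W$. Hence $f_{ij}^n$ is integral over
$\cO(W)$. So, in a local frame of $\alpha_i$ whose $n$-th power is $1$, the
section $f_{ij}$ is an algebraic function of $\pi_i(x)$. Such a function can
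branch only over a proper closed subset of $A/Z_i$, and so it does not branch
along $D$. The $e_{ij}$ are single valued. Thus $\zeta$ is not branched along
$D$, and this case does not occur.
\end{pf}

\section{Fibres of the map $\phi_L$}

Let $\Gamma$ be a $g$-dimensional irreducible component of $A\times_\PP A$,
and let $Y$ be a desingularization of $\Gamma$. The projections $p,q:Y\lrar A$
are generically finite and surjective, and $\phi\circ p=\phi\circ q$. At a
general point $y\in Y$, put
\[
M_y=dq_y\circ(dp_y)^{-1}\in GL(T_A).
\]
Thus $\Gamma$ is locally the graph of a map with differential $M$, and
$d\phi_{q(y)}\circ M_y=d\phi_{p(y)}$. Exchanging $p$ and $q$ replaces $M$ by
$M^{-1}$.

We say that an abelian subvariety $B$ is \emph{matched} with an abelian
subvariety $B'$ if $M_y(T_B)=T_{B'}$ for general $y$. In that case
$\TT_{B,p(y)}=\TT_{B',q(y)}$. We call $B$ \emph{matched} if such a $B'$
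exists. The identity component of an intersection of matched subvarieties is
matched.

\begin{lemma}\label{perp}
If $B$ is matched with $B'$, then $B^\perp$ is matched with $B'^\perp$.
\end{lemma}
\begin{pf}
We may assume $0<b=\dim B<g$. On $Y$, consider the semipositive forms
\[
\beta=p^*\lambda_{B^\perp},\quad \beta'=q^*\lambda_{B'^\perp},\quad
\gamma=p^*\lambda_B,\quad \gamma'=q^*\lambda_{B'} .
\]
Clearly $\gamma^{b+1}=\gamma'^{\,b+1}=0$. At a general point, $\beta$ and
$\beta'$ have the same kernel, of dimension $b$. So any product of $g-b+1$ of
these two forms vanishes, and in particular
$(\beta-\beta')^2\beta^{g-b-1}=0$. As $p^*L\simeq q^*L$, the form
$\gamma'-\gamma$ is cohomologous to $\beta-\beta'$. Expanding, we get
\[
0=\int_Y\gamma'^{\,b+1}\beta^{g-b-1}
 =(b+1)\int_Y\gamma^b(\gamma'-\gamma)\beta^{g-b-1}
 =(b+1)\int_Y\gamma^b\gamma'\beta^{g-b-1}.
\]
The last integrand is non-negative, so it vanishes. At a general point,
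$\ker\gamma$ has dimension $g-b$ and $\beta$ is positive definite on it. There
the integrand is a positive multiple of the trace of $\gamma'|_{\ker\gamma}$
with respect to $\beta$. Hence $\ker\gamma=\ker\gamma'$, which is the
assertion.
\end{pf}

Let $\cC(B)$ denote the set of abelian subvarieties $C\subset B$ such that
$\Sigma_B$ contains a torsion translate of $C$.

\begin{lemma}\label{nonzero}
Suppose $B$ is matched with $B'$ and $M_y|_{T_B}$ is not constant in $y$. Then
$\cC(B)$ has a non-zero element.
\end{lemma}
\begin{pf}
For $v\in T_{B'}$, the section
\[
\zeta_v(y)=d\phi_{q(y)}(v)=d\phi_{p(y)}(M_y^{-1}v)
\]
is regular on all of $Y$, by the first expression. So it is a $B$-field.

Suppose that no $\zeta_v$ is branched along any divisor. By purity of the
branch locus, the entries of $M|_{T_B}$ are then rational functions on a
connected finite \'etale cover $A_1$ of $A$, dominated by $Y$. Let $\xi$ be an
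invariant $1$-form on $A$ which vanishes on $T_{B'^\perp}$. By \ref{perp}, the
form $q^*\xi=\xi\circ M\circ dp$ involves only these entries. So it comes from
a rational $1$-form on the abelian variety $A_1$. This form is regular, because
its pullback to $Y$ is regular. Hence it is invariant. Thus $M|_{T_B}$ is
constant, contrary to the hypothesis.

So some $\zeta_v$ is branched along a divisor $D$. By \ref{perp}, in
coordinates adapted to $T_B\oplus T_{B^\perp}$ and $T_{B'}\oplus T_{B'^\perp}$,
$\Gamma$ is locally the graph of a product of two maps. Thus the entries of
$M|_{T_B}$ are killed by the vector fields in $T_{B^\perp}$, and so they are
algebraic over the function field of $A/B^\perp$. It follows that
$B^\perp\subset\St(D)$. By \ref{key}, $\St(D)^\perp$ is a non-zero element of
$\cC(B)$.
\end{pf}

\begin{lemma}\label{transfer}
Suppose $B$ is matched with $B'$, and let $C'\in\cC(B')$. Then there is a
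$C\in\cC(B)$ with $M_y(T_{C^\perp})\subset T_{C'^\perp}$ for general $y$.
\end{lemma}
\begin{pf}
We may assume $C'\neq 0$. Let $a$ be a torsion point with
$a+C'\subset\Sigma_{B'}$. After replacing $Y$ by a generically finite cover,
we can write $q=q_1+q_2$, with $q_1:Y\lrar C'$ and $q_2:Y\lrar C'^\perp$. We
can also arrange that the torsion line bundle $q_2^*\psi_L(a)$ is trivial.

The morphism $y\mapsto\phi(a+q_2(y))$ then gives a line subbundle
$q_2^*L^{-1}\subset V^*\otimes\cO_Y$. Tensoring it with
$q^*L=q_1^*L_{C'}\otimes q_2^*L$ and using the Euler sequence, we obtain
\[
j:q_1^*L_{C'}\lrar q^*\phi^*T_\PP=p^*\phi^*T_\PP .
\]
The image of $j$ at $y$ is the direction from $\phi(q(y))$ to
$\phi(a+q_2(y))$. For general $y$ these points are distinct, as $\phi$ is
finite. Since $a+q_2(y)=q(y)+(a-q_1(y))$ and $a-q_1(y)\in\Sigma_{B'}$, this
direction lies in $\TT_{B',q(y)}=\TT_{B,p(y)}$.

There are only countably many abelian subvarieties $C$. So we can choose
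$y\in Y$ such that the inclusion $M_y(T_{C^\perp})\subset T_{C'^\perp}$, for
any $C$, implies the same inclusion at the general point. We also require that
$p$ and $q$ are \'etale at $y$, that $j$ does not vanish at $y$, and that
$\phi_{L_{C'}}$ is an immersion at $q_1(y)$.

Let $\xi$ be any non-zero linear form on $T_A/T_{C'^\perp}=T_{C'}$. Choose
$\theta_0,\theta\in H^0(L_{C'})$ such that, at $q_1(y)$, the section
$\theta_0$ does not vanish and $\theta/\theta_0$ vanishes with differential
$\xi$. Let $D$ be the image under $p$ of the component of $\{q_1^*\theta=0\}$
through $y$. On a desingularization of the corresponding double cover of $Y$,
the square root $\sqrt{q_1^*(\theta_0\theta)}$ is a regular section of the
pullback of $q_1^*L_{C'}$. Its image under $j$ is a $B$-field, branched along
$D$.

By \ref{perp}, $M(T_{B^\perp})=T_{B'^\perp}\subset T_{C'^\perp}$. So the
vector fields in $T_{B^\perp}$ are tangent to $D$, and
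$B^\perp\subset\St(D)$. By \ref{key}, $C=\St(D)^\perp$ belongs to $\cC(B)$.
The vectors of $T_{C^\perp}$ are tangent to every branch of $D$ at $p(y)$, so
$\xi$ vanishes on $M_y(T_{C^\perp})$.

Thus the dual of $T_A/T_{C'^\perp}$ is the union, over $C\in\cC(B)$, of the
subspaces of forms vanishing on $M_y(T_{C^\perp})$. A complex vector space of
finite dimension is not a countable union of proper subspaces. Hence
$M_y(T_{C^\perp})\subset T_{C'^\perp}$ for some $C\in\cC(B)$.
\end{pf}

Let $B_1,...,B_k$ and $\Al$ be as in \ref{main}, and put $A_0=\Al^\perp$.

\begin{pro}\label{blocks}
a) $M_y$ permutes the subspaces $T_{B_1},...,T_{B_k}$.

b) $M_y$ preserves $T_{A_0}$, and $M_y|_{T_{A_0}}$ does not depend on $y$.
\end{pro}
\begin{pf}
We first make two observations.

1) If $B$ is matched with $B'$, then every maximal element $C$ of $\cC(B)$ is
matched with an element of $\cC(B')$. Indeed, applying \ref{transfer} first to
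$M^{-1}$ and then to $M$, we find $C'\in\cC(B')$ and $C_1\in\cC(B)$ with
\[
T_{C_1^\perp}\subset M^{-1}(T_{C'^\perp})\subset T_{C^\perp}.
\]
So $C\subset C_1$. By maximality, all these inclusions are equalities, and
\ref{perp} shows that $C$ is matched with $C'$.

2) If $B\neq 0$ and $B\in\cC(B)$, then $B$ is linear. Indeed,
$\phi(x+a+B)\subset\TT_{B,x}$ for some $a$ and all $x\in A^o$. Both sides have
dimension $\dim B$, so they are equal and \ref{linear} applies.

a) Let $B$ be the smallest matched subvariety containing $B_i$, and let it be
matched with $B'$. As $\phi(x+B_i)=\TT_{B_i,x}\subset\TT_{B,x}$, we have
$B_i\in\cC(B)$. By 1), a maximal element of $\cC(B)$ containing $B_i$ is
matched. So it equals $B$, and $B'\in\cC(B')$. By 2), $B$ and $B'$ are linear,
and hence $B=B_i$. The same argument for $M^{-1}$, applied to a maximal linear
subvariety containing $B'$, shows that $B'$ is maximal.

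b) By a) and \ref{perp}, $A_0$ is matched with itself. Using \ref{perp} again,
we can write $A_0$ as an orthogonal sum of minimal non-zero matched
subvarieties. Suppose $M$ is not constant on one of them, say $B$. By
\ref{nonzero}, a maximal element of $\cC(B)$ is non-zero, and by 1) it equals
$B$. So $B$ is linear, which is impossible as $B\subset A_0$.
\end{pf}

\section{Degree and birationality of $\phi_L$}

In this section we prove \ref{main} and \ref{num}.

Let $\phi_i:B_i\lrar\PP_i\simeq\PP^{b_i}$ be the morphism given by $L_{B_i}$.
It is surjective, of degree $L_{B_i}^{b_i}=(b_i+1)!$. Put
$Q=\PP_1\times...\times\PP_k$. By \ref{orth}, the sum map
\[
\mu:B_1\times...\times B_k\times A_0\lrar A
\]
is an isogeny, and $\mu^*L$ is the exterior product of the restrictions of
$L$. So there is a finite morphism $F:Q\times A_0\lrar\PP$ with
\[
\phi\circ\mu=F\circ(\phi_1\times...\times\phi_k\times\id).
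\]
When all the other coordinates are fixed, $F$ embeds $\PP_i$ linearly. This
has the following consequence.
\[
\mbox{If }h\in\textstyle\prod_i\Aut(\PP_i)\mbox{ and }F\circ(h\times\id)=F,
\mbox{ then }h=\id. \eqno{(*)}
\]
Indeed, to see that $h_i=\id$, place each of the other coordinates at a fixed
point of the corresponding $h_j$.

The group $\Delta=\ker\mu$ lies in $\prod_iK(L_{B_i})\times K(L_{A_0})$. So it
acts on $Q\times A_0$, and it preserves $F$. By $(*)$, an element of $\Delta$
whose last coordinate is zero acts trivially on every $\PP_i$, hence it is
zero. Thus $\Al\simeq B_1\times...\times B_k$, and
\[
P=(Q\times A_0)/\Delta
\]
is a smooth projective bundle with fibre $Q$ over $A_0/\Delta=A/\Al$. We
obtain a factorization $\phi=f\circ\pi$, where $\pi:A\lrar P$ is finite of
degree $\prod_i(b_i+1)!$.

As in [9], Lemma 2.3, we control automorphisms by the fixed point formula of
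Atiyah and Bott [1].

\begin{lemma}\label{fixed}
Every automorphism $\sigma$ of $P$ with $f\circ\sigma=f$ has a fixed point.
\end{lemma}
\begin{pf}
The sheaf $\cO_P$ is a direct summand of $\pi_*\cO_A$. So $f^*\cO(1)$ has no
higher cohomology, and its space of sections is $V$. The natural lift of
$\sigma$ to $f^*\cO(1)$ acts trivially on $V$. Its Lefschetz number is
therefore $\dim V\neq 0$.
\end{pf}

\begin{pro}\label{galois}
There is a finite group $G$ of automorphisms of $P$ such that $f$ identifies
$P/G$ with the normalization of $\phi(A)$. It acts on $A/\Al$, and only its
identity element acts there by a translation.
\end{pro}
\begin{pf}
The universal cover of $P$ is $\tilde P=Q\times T_{A_0}$. Let $\Lambda$ be the
covering group and $\tilde f:\tilde P\lrar\PP$ the induced map. Let $\tilde G$
be the group of automorphisms $h\times\alpha$ of $\tilde P$ which preserve
$\tilde f$, where $h\in\Aut(Q)$ and $\alpha$ is affine. Those with
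$h\in\prod_i\Aut(\PP_i)$ and $\alpha$ a translation form a normal subgroup
$\tilde G_0$, which contains $\Lambda$.

We claim that $\tilde G_0=\Lambda$. By $(*)$, an element of $\tilde G_0$ is
determined by $\alpha$. So $\tilde G_0$ is commutative, and each of its
elements descends to $P$. By \ref{fixed}, the induced translation of $A/\Al$
is zero. After composing with an element of $\Lambda$ we get $\alpha=\id$, and
the claim follows from $(*)$.

Thus $G=\tilde G/\Lambda$ acts faithfully on $P$. It is finite, since it
preserves the finite map $f$. Suppose $h\times\alpha\in\tilde G$, with
$\alpha$ a translation. As before, we may assume $\alpha=\id$. Then
$V\subset W\otimes H^0(L_{A_0})$, where $W$ is an eigenspace of $h$ in
$H^0(Q,\cO(1,...,1))=H^0(L_{\Al})$. By \ref{restr} b), $h=\id$.

It remains to show that a general fibre of $f$ is a single orbit. Let $x\in A$
be general and $\phi(x')=\phi(x)$. Then $(x,x')$ is a general point of a
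component $\Gamma$, as in Section 4. Lift $x$ and $x'$ to
$B_1\times...\times B_k\times T_{A_0}$. By \ref{blocks}, $\Gamma$ is given near
this point by equations
\[
x'_{w(i)}=\gamma_i(x_i)\quad(1\leq i\leq k),\qquad x'_0=\alpha(x_0),
\]
where $w$ is a permutation, the $\gamma_i$ are local isomorphisms and $\alpha$
is affine.

Fixing all coordinates except $x_i$, we get linear embeddings $\iota$ of
$\PP_i$ and $\iota'$ of $\PP_{w(i)}$ into $\PP$, such that
$\iota\circ\phi_i=\iota'\circ\phi_{w(i)}\circ\gamma_i$ on an open set. They
have the same image, so $\phi_{w(i)}\circ\gamma_i=h_i\circ\phi_i$ with
$h_i=\iota'^{-1}\circ\iota$. The $h_i$ define an $h\in\Aut(Q)$. The map
$h\times\alpha$ preserves $\tilde f$ on an open set, hence everywhere. Its
class in $G$ sends $\pi(x)$ to $\pi(x')$.
\end{pf}

This proves \ref{main} b). Let $G_L$ be the group of automorphisms $\sigma$ of
the variety $A$ with $\phi\circ\sigma=\phi$. If $k=0$, then $P=A$ and $G=G_L$.
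So \ref{main} c) follows from the next lemma, which holds for every $k$.

\begin{lemma}\label{group}
Taking linear parts identifies $G_L$ with the group of automorphisms of
$(A,c_1(L))$ which fix $K(L)$ pointwise.
\end{lemma}
\begin{pf}
A translation in $G_L$ preserves $L$, so it is $t_\epsilon$ with
$\epsilon\in K(L)$ and $\rho_\epsilon$ a scalar. Hence $\epsilon=0$. Now let
$\sigma\in G_L$ have linear part $u$. Then $u$ preserves $c_1(L)$. For
$\epsilon\in K(L)$, the relation
$\sigma\circ t_\epsilon=t_{u\epsilon}\circ\sigma$ gives
$\phi\circ t_\epsilon=\phi\circ t_{u\epsilon}$, so $u\epsilon=\epsilon$.

Conversely, let $u$ preserve $c_1(L)$ and fix $K(L)$ pointwise. Choose
$\sigma$ with linear part $u$ and $\sigma^*L\simeq L$. Then
$\phi\circ\sigma=R\circ\phi$ for some $R\in GL(V^*)$. As $\sigma$ commutes
with the $t_\epsilon$, the line $\CC R$ is stable under conjugation by $K(L)$.
So $R$ is a multiple of some $\rho_\epsilon$, and
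$t_{-\epsilon}\circ\sigma\in G_L$.
\end{pf}

\begin{lemma}\label{kummer}
If $k=0$ and $G_L$ is non-trivial, then $A$ has a subvariety of Kummer type.
\end{lemma}
\begin{pf}
Let $u\in G_L$ have prime order. By \ref{fixed} it has a fixed point, which we
take as the origin. Put $B=(1-u)A$. Then $u$ is the identity on $B^\perp$, and
its group $\Phi$ of fixed points in $B$ is finite.

The natural lift of $u$ to $L=\phi^*\cO(1)$ acts trivially on $V$ and on the
fibres over the fixed points. On $L_B\boxtimes L_{B^\perp}$ it is the product
of its restriction to $L_B$ with the identity, since the two agree over the
origin. Hence $V\subset H^0(L_B)^u\otimes H^0(L_{B^\perp})$. By \ref{restr}
b), $u$ acts trivially on $H^0(L_B)$. Then \ref{group}, applied to $B$, gives
$K(L_B)\subset\Phi$.

The fixed point formula now reads $h^0(L_B)=|\Phi|/\det(1-du|_{T_B})$. As
$|\Phi|=|\det(1-du|_{T_B})|^2$, we get $|\Phi|=h^0(L_B)^2=|K(L_B)|$. So
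$K(L_B)=\Phi$.
\end{pf}

\noindent{\bf Proof of \ref{main} a): }
Suppose there is no subvariety of either kind. Then $k=0$, and $G$ is trivial
by \ref{kummer}. So $\deg\phi=1$. Conversely, $\phi_{L_B}$ has degree
$(\dim B+1)!>1$ if $B$ is linear, and it has degree $>1$ by \ref{group} if $B$
is of Kummer type. By \ref{restr} a), $\phi_L$ is then not birational.
\hfill$\Box$\medskip

\noindent{\bf Proof of \ref{num}: }
Let $B$ be of Kummer type and of dimension $b$, with $u$ of order $\ell$. As
$1-u$ is an isogeny, $1+u+...+u^{\ell-1}=0$. So $H_1(B,\ZZ)$ is a torsion free
module of rank $2b/(\ell-1)$ over the ring of $\ell$-th cyclotomic integers,
and $K(L_B)\simeq(\ZZ/\ell\ZZ)^{2b/(\ell-1)}$. Hence
\[
L_B\mbox{ has type }(1,...,1,\ell,...,\ell),\mbox{ with }\ell
\mbox{ occurring }b/(\ell-1)\mbox{ times.}\eqno{(**)}
\]
Now b) follows from \ref{main} a). For a), note that
$\ell^{b/(\ell-1)}\geq 2^b$ forces $\ell=2$, and that $b+1\geq 2^b$ forces
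$b=1$. In both cases $L_B$ has type $(2,...,2)$.\hfill$\Box$

\section{Situation for the type $(1,...,1,2,...,2,4,...,4)$}

We now prove \ref{types}. Let $(A,L)$ and $s$ be as in its statement. Then
$h^0(L)=2^g\geq g+2$ and the type contains a $4$. So part a) follows from
\ref{num} b). For the other parts we study the base points of $L$, using
products of translated sections as in the theorems of Lefschetz and Ohbuchi.

Take a symplectic basis $e_1,...,e_g,e'_1,...,e'_g$ of the period lattice, with
$\langle e_i,e'_i\rangle=\delta_i$, and replace $e_1,...,e_s$ by their doubles.
This gives an isogeny $\varpi:\tilde A\lrar A$, with kernel
$E\simeq(\ZZ/2\ZZ)^s$, such that $\varpi^*L\simeq N^2$. Here $N$ has type
$(1,...,1,2,...,2)$ and $h^0(N)=2^s$. For $i\leq s$, the Riemann form of $N$
takes the value $\frac12$ on $(e_i,e'_i)$. Hence $E\cap K(N)=0$.

\begin{lemma}\label{rank}
Suppose $L$ has a base point. Then, for general $z\in\tilde A$, the points
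$\phi_N(z+\epsilon)$, $\epsilon\in E$, span a projective space of dimension
less than $2^{s-1}$.
\end{lemma}
\begin{pf}
Let $\varpi(x)$ be a base point and let $a\in\tilde A$ be general. For
$\theta,\theta'\in H^0(N)$, the product $t_a^*\theta\cdot t_{-a}^*\theta'$ is a
section of $N^2$. Its trace is a section of $L$, so it vanishes at
$\varpi(x)$. Let $v(z)\in H^0(N)^*$ represent $\phi_N(z)$. We get a relation
\[
\sum_{\epsilon\in E}c_\epsilon\,v(x+a+\epsilon)\otimes v(x-a+\epsilon)=0,
\]
with all $c_\epsilon\neq 0$. By Sylvester's inequality, the ranks of the two
families of vectors add up to at most $2^s$. Both ranks equal the rank at a
general point $z$.
\end{pf}

\begin{pro}\label{sone}
Suppose $s=1$ and $L$ has a base point. Then $A$ has an abelian subvariety
$B$, with $0<\dim B<g$ and $h^0(L_B)=2^{\dim B-1}$.
\end{pro}
\begin{pf}
Let $E=\{0,\epsilon\}$. By \ref{rank}, $\phi_N\circ t_\epsilon=\phi_N$. By the
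Decomposition Theorem ([2], 4.3.1), $(\tilde A,N)$ is a product
$(A_1,N_1)\times(A_2,N_2)$, where $|N_1|$ has no fixed component and $N_2$ is
principal. Here $A_1\neq 0$, as $h^0(N)=2$.

The first coordinate of $\epsilon$ preserves $\phi_{N_1}$. So it lies in
$K(N_1)$ and acts by a scalar, hence it is zero. Thus $\epsilon\in A_2$, and
we can take $B=A_2/E$.
\end{pf}

\begin{pro}\label{stwo}
Suppose $s=2$ and $A$ is simple. Then $L$ is base point free.
\end{pro}
\begin{pf}
As $\tilde A$ is simple, $|N|$ has no fixed component and every non-zero
effective divisor is ample. Since $E\cap K(N)=0$, we have
$\phi_N\circ t_\epsilon\neq\phi_N$ for $0\neq\epsilon\in E$.

Suppose $L$ has a base point. By \ref{rank}, the four points
$\phi_N(z+\epsilon)$ span a line $\gamma(z)\subset\PP^3$. The rational map
$\gamma$ to the Grassmannian is $E$-invariant. It is not constant, because
$\phi_N(\tilde A)$ spans $\PP^3$. For each non-zero $\epsilon\in E$, the
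Pl\"ucker coordinates of $\gamma$ are given by the sections
\[
\theta\cdot t_\epsilon^*\theta'-\theta'\cdot t_\epsilon^*\theta
\in H^0(N\otimes t_\epsilon^*N),\qquad \theta,\theta'\in H^0(N).
\]
Let $D_\epsilon$ be the fixed part of the linear system which they span. Its
moving part depends only on $\gamma$. Let $H$ be a general member of the
moving part. Then $N\otimes t_\epsilon^*N\simeq\cO(H+D_\epsilon)$.

The three line bundles $t_\epsilon^*N$ are pairwise non-isomorphic, so some
$D_\epsilon$ is non-zero. It is invariant under $K(N)$, so it descends to
$\tilde A/K(N)$, and $\chi(D_\epsilon)\geq|K(N)|=16$. Likewise $H$ is non-zero
and $E$-invariant, so $\chi(H)\geq 4$. Minkowski's inequality for the
determinants of positive definite hermitian forms now gives
\[
2\cdot 4^{1/g}=\chi(N^2)^{1/g}\geq\chi(H)^{1/g}+\chi(D_\epsilon)^{1/g}
\geq 4^{1/g}+16^{1/g},
\]
a contradiction.
\end{pf}

Together, \ref{sone} and \ref{stwo} prove \ref{types} b).

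For \ref{types} c), suppose first that some $L_B$ has one of the five listed
types. Then $\phi_{L_B}$ is not birational, because either
$h^0(L_B)\leq\dim B+1$ or $L_B$ has type $(2,2)$. By \ref{restr} a), $\phi_L$
is not birational. Conversely, suppose there is no such $B$. By \ref{sone},
$L$ is base point free. By $(**)$ and the definition of a linear subvariety,
$A$ itself is neither of Kummer type nor linear, and a proper subvariety of
either kind would have type $(2)$, $(1,3)$ or $(2,2)$. So $\phi_L$ is
birational, by \ref{main} a).

\section{Some remarks}

a) The criterion \ref{main} a) fails when there are base points, even if $A$
is simple and $h^0(L)$ is exponentially large.

\begin{pro}\label{example}
For every $g\geq 5$ there is a pair $(A,L)$ of dimension $g$, with
$\End(A)=\ZZ$ and $h^0(L)=2^{\lceil g/2\rceil}\geq g+2$, such that $\phi_L$ is
not birational. This $A$ has no subvariety which is linear or of Kummer type.
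\end{pro}
\begin{pf}
Let $(J,\Theta)$ be the Jacobian of a hyperelliptic curve of genus $g$ with
$\End(J)=\ZZ$ (see [14]). Put $n=\lceil g/2\rceil+1$, so that $2n-3\leq g$, and
choose distinct Weierstrass points $w_1,...,w_n$. For a subset
$S\subset\{1,...,n\}$ of even cardinality, put
$\eta_S=\sum_{i\in S}(w_i-w_1)$. These points are distinct, and they form a
subgroup of $J[2]$ of order $2^{n-1}$.

Let $A\lrar J$ be the isogeny of degree $2^{n-1}$ which trivializes the line
bundles $\psi_\Theta(\eta_S)$, and let $L$ be the pullback of $\cO(\Theta)$.
By the projection formula, $H^0(L)$ has a basis $\{\theta_S\}$, where the
divisor of $\theta_S$ is the pullback of $t_{\eta_S}^*\Theta$.

Fay's trisecant identity ([10], Chapter IIIb, \S 2) implies that, for distinct
points $x_1,...,x_4$ of the curve, the three divisors
\[
\Theta+t_{x_3+x_4-x_1-x_2}^*\Theta,\quad
t_{x_3-x_1}^*\Theta+t_{x_4-x_2}^*\Theta,\quad
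t_{x_4-x_1}^*\Theta+t_{x_3-x_2}^*\Theta
\]
lie in a pencil. Apply this to $w_a,w_b,w_c,w_d$ and translate by $\eta_T$,
where $T$ is disjoint from $\{a,b,c,d\}$. We get a linear relation between
\[
\theta_T\,\theta_{T\cup\{a,b,c,d\}},\quad
\theta_{T\cup\{a,c\}}\,\theta_{T\cup\{b,d\}},\quad
\theta_{T\cup\{a,d\}}\,\theta_{T\cup\{b,c\}}.
\]
All its coefficients are non-zero, because the three divisors are distinct.

By induction on $|S|$, the function field of $\phi_L(A)$ is therefore generated
by the quotients $\theta_{ij}/\theta_\emptyset$. Now take $T=\emptyset$ and two
different orderings of $\{1,2,i,j\}$. The two relations show that
$\theta_{12}\theta_{ij}$ is a linear combination of $\theta_{1i}\theta_{2j}$
and $\theta_{1j}\theta_{2i}$. So the field is generated by the $2n-3$ functions
\[
\theta_{12}/\theta_\emptyset,\quad \theta_{1j}/\theta_\emptyset,\quad
\theta_{2j}/\theta_\emptyset\qquad(3\leq j\leq n).
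\]
Hence $\phi_L(A)$ is rational or has dimension less than $g$, and $\phi_L$ is
not birational.

Finally, $A$ is simple, its only automorphisms are $\pm 1$, and $h^0(L)$ is
neither $g+1$ nor $2^g$. This gives the last assertion.
\end{pf}

b) For the types of \ref{iyer} with $s\geq 3$, one question remains open: can
$L$ have a base point when $A$ is simple? By \ref{types} a), a negative answer
would show that $\phi_L$ is a birational morphism on every simple abelian
variety of these types.

\end{document}
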